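# On the Gelfand–Kirillov Conjecture for Frobenius Lie Algebras

Claude

*Autonomous unpublished manuscript*

## INTRODUCTION

Let $L$ be a Lie algebra of finite dimension over a field $k$ of characteristic zero. We write $D(L)$ for the division ring of fractions of $U(L)$, $R(L)$ for the Poisson field of fractions of $S(L)$, and $i(L)$ for the index. Put $c(L)=\frac12(\dim L+i(L))$. A commutative polarization (CP) is an abelian subalgebra $P$ of dimension $c(L)$, and it provides a maximal subfield $D(P)$ of $D(L)$ [O2]. Elashvili and Ooms [EO] found CP's in many Frobenius Lie algebras ($i(L)=0$) and in many, but not all, square integrable ones ($i(L)=\dim Z(L)$).

Behind this lies the conjecture of Gelfand and Kirillov [GK1]: if $L$ is algebraic, then $D(L)$ is a Weyl field $D_n(K)=\operatorname{Frac}A_n(K)$, with $K$ purely transcendental over $k$. It holds for $\mathfrak{sl}_n$ [GK1], for solvable $L$ [BGR], [J], [Mc], and in dimension at most eight [AOV2]. It also holds for certain semi-direct products [N], including a class of Frobenius Lie algebras [O3]. It is false in general [AOV1], [P]. The published counterexamples known to us have index at least three.

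We determine the values of the index for which the conjecture is always true. In index zero it holds with no further assumption: $L$ need not be algebraic or have a CP, and $k$ need not be algebraically closed. In fact the following are equivalent (Theorem 2.4):

1. $L$ is Frobenius.
2. $D(L)\cong D_n(k)$ for some $n$.
3. $R(L)$ is generated over $k$ by Darboux coordinates.

On the other hand, the conjecture fails in every positive index (Theorem 5.1). The counterexample of index one is a parabolic subalgebra of $\mathfrak{sp}_6$. Its generic coadjoint orbit is rational over the field of invariants, so the earlier obstructions do not detect it.

Sections 3 and 4 give a form of the conjecture that holds for all algebraic $L$. After a finite extension of its center, $D(L)$ is the division ring of differential operators of a commutative field (Theorem 4.1). This field replaces $D(P)$ when there is no CP. No extension is needed if the Frobenius semiradical $F(L)$ is solvable. It follows that the conjecture holds for all algebraic square integrable Lie algebras (Corollary 3.3). If $F(L)$ is solvable and the generic stabilizer is connected, then $D(L)$ is a Weyl field over its center precisely when the coadjoint quotient has a rational section (Theorem 3.4). We do not obtain a criterion covering all algebraic Lie algebras.

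The reductions along abelian and Heisenberg ideals in section 1 are old. The closest versions are those of Nghiem [N], Sadetov [S] and Yakimova [Y]. We carry them out for Lie algebroids, which retains all of $D(L)$ and gives the same result for $D(L)$ and $R(L)$. What remains in index zero is a single de Rham class, which can therefore be computed in $R(L)$.

Section 5 uses reduction modulo a prime, following Premet [P], and the Poisson bracket this puts on the center, as in [BK], [T]. Unramified Brauer classes are a standard tool in rationality questions. For valuations of Poisson fields see [GZ].

## 1. PRELIMINARIES AND A GENERAL REDUCTION

For a finitely generated field extension $E/K$, let $\mathcal D(E/K)$ be the division ring of fractions of the ring of $K$-linear differential operators on $E$. Let $\mathcal R(E/K)$ be the Poisson field $\operatorname{Frac}S_E(\operatorname{Der}_KE)$. If $E=K(q_1,\dots,q_n)$ is purely transcendental, these are $D_n(K)$ and the field $R_n(K)=K(p,q)$ with its standard bracket. We write $A_m=A_m(k)$.

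**DEFINITION 1.1** A *pair* $(E,\mathfrak a)$ consists of a finitely generated field extension $E$ of $k$ and a finite-dimensional $E$-space $\mathfrak a$ containing $E$ as a line. The space $\mathfrak a$ carries a $k$-Lie bracket such that
$$[E,E]=0,\qquad[\mathfrak a,E]\subset E,\qquad[x,uy]=u[x,y]+[x,u]y\quad(x,y\in\mathfrak a,\ u\in E).$$

Thus $\mathfrak a$ is a Lie algebroid, acting on $E$ by derivations. The kernel $\mathfrak g$ of this action is a Lie algebra over $E$. We call the pair *reduced* if $\mathfrak g/E$ is semi-simple or zero. In that case $\mathfrak g=E\oplus\mathfrak s$ with $\mathfrak s=[\mathfrak g,\mathfrak g]$. Ideals of $\mathfrak a$ are understood to be $E$-subspaces.

Let $U(\mathfrak a)$ and $S(\mathfrak a)$ be the enveloping algebra of the algebroid and its symmetric algebra over $E$, with $1\in\mathfrak a$ identified with the unit. The second is a Poisson algebra. In both, the ordered monomials in a basis of $\mathfrak a$ modulo $E$ form a left $E$-basis [Ri]. So both are Noetherian domains, and we denote their rings of fractions by $D(\mathfrak a)$ and $R(\mathfrak a)$. The pair $(k,k\oplus L)$ gives $D(L)$ and $R(L)$.

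**LEMMA 1.2** Let $V\supset E$ be a commutative ideal of $\mathfrak a$. Put $E'=E(V)$ and $\mathfrak a'=E'\mathfrak a$. Then:

1. $E'$ is purely transcendental over $E$, and $(E',\mathfrak a')$ is a pair with $\mathfrak a'/E'=E'\otimes_E\mathfrak a/V$.
2. This pair is the same whether it is formed in $D(\mathfrak a)$ or in $R(\mathfrak a)$.
3. $D(\mathfrak a')=D(\mathfrak a)$, and $S(\mathfrak a')$ is a localization of $S(\mathfrak a)$.

*Proof.* In both rings $V$ generates a polynomial ring over $E$. Let $x_1,\dots,x_r$ be a basis of $\mathfrak a$ modulo $V$. Each $x_i$ acts on $E'$ by the unique derivation extending its action on $V$. In both rings,
$$[ux_i,wx_j]=uw[x_i,x_j]+u[x_i,w]x_j-w[x_j,u]x_i\qquad(u,w\in E').$$
Clearing denominators shows that the ordered monomials in the $x_i$ are left independent over $E'$. Hence $U(\mathfrak a)\subset U(\mathfrak a')\subset D(\mathfrak a)$, and $S(\mathfrak a')=E'[x_1,\dots,x_r]$. ∎

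**LEMMA 1.3** Let $\mathfrak h\subset\mathfrak g$ be an ideal of $\mathfrak a$ which is a Heisenberg algebra with center $E$ and standard basis $1,p_1,\dots,p_m,q_1,\dots,q_m$. Then there is a pair $(E,\mathfrak a')$ with $\mathfrak a'/E\cong\mathfrak a/\mathfrak h$ and
$$U(\mathfrak a)=A_m\otimes_kU(\mathfrak a'),\qquad S(\mathfrak a)=k[p,q]\otimes_kS(\mathfrak a').$$

*Proof.* Let $\mathfrak q\cong S_E^2(\mathfrak h)$ be the space of polynomials of degree at most two in $E[p,q]$. Symmetrization identifies $\mathfrak a+\mathfrak q\subset S(\mathfrak a)$ with a left $E$-subspace of $U(\mathfrak a)$, and it preserves brackets. On $\mathfrak q\times\mathfrak q$ this is a well-known property of the Weyl algebra. On $\mathfrak a\times\mathfrak q$ it holds because $\mathfrak a$ acts by derivations preserving $\mathfrak h$. Note that $\mathfrak q$ is an ideal of $\mathfrak a+\mathfrak q$ commuting with $E$.

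Let $\mathfrak a'$ be the centralizer of all $p_i,q_i$ in $\mathfrak a+\mathfrak q$. Then $\mathfrak a'\cap\mathfrak q=E$. Take $x\in\mathfrak a$. The brackets among the $p_i,q_i$ lie in $k$ and are killed by $x$. So $\operatorname{ad}x$ acts on the $p_i,q_i$, modulo $E$, by a matrix in $\mathfrak{sp}_{2m}(E)$. Hence $x-\mu(x)\in\mathfrak a'$ for some $\mu(x)\in\mathfrak q$. Therefore
$$\mathfrak a'/E\cong(\mathfrak a+\mathfrak q)/\mathfrak q\cong\mathfrak a/\mathfrak h.$$

Let $(x_j)$ be a basis of $\mathfrak a$ modulo $\mathfrak h$. Filtering by the degree in the $x_j$, we see that the ordered monomials in the $p_i$, $q_i$ and $x_j-\mu(x_j)$ form an $E$-basis of $U(\mathfrak a)$ and of $S(\mathfrak a)$. This gives both decompositions. ∎

**LEMMA 1.4** If $(E,\mathfrak a)$ is not reduced, then Lemma 1.2 applies with $V\ne E$, or Lemma 1.3 applies with $m>0$.

*Proof.* Let $x\in\mathfrak a$ and let $T$ be an $E$-linear endomorphism of $\mathfrak g/E$. In a basis, $\operatorname{ad}x$ is the sum of a matrix and the derivation applied to the coordinates. So $\operatorname{tr}[\operatorname{ad}x,T]=[x,\operatorname{tr}T]$, and the Killing form of $\mathfrak g/E$ is $\mathfrak a$-invariant.

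The radical of $\mathfrak g/E$ is the orthogonal of the derived algebra, hence is $\mathfrak a$-stable. So is the last nonzero term $\mathfrak h/E$ of its derived series. The center $V$ of $\mathfrak h$ is a commutative ideal of $\mathfrak a$. If $V=E$, then $\mathfrak h$ is a Heisenberg algebra. ∎

The same invariance shows that, for a reduced pair, the Casimir element of $\mathfrak s$ is central in $U(\mathfrak a)$, and likewise in $S(\mathfrak a)$.

**THEOREM 1.5** There exist $m\ge0$ and a reduced pair $(E,\mathfrak a)$, with $E$ purely transcendental over $k$, such that
$$D(L)\cong\operatorname{Frac}(A_m\otimes U(\mathfrak a))$$
and the Poisson algebra $\mathcal O=k[p,q]\otimes S(\mathfrak a)$ is a localization of $S(L)$. Given a commutative ideal $V$ of $L$, we may take $E$ purely transcendental over $R(V)$. Furthermore:

1. In $R(L)$ we have $L\subset\mathfrak a+E[p,q]$. So $E$ is $L$-stable, and there is an induced map $\pi:E\otimes L\to\mathfrak a/E$.
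2. Let $\mathfrak m$ be the kernel of $E\otimes L\to\operatorname{Der}E$. Then $\pi$ induces a surjective homomorphism $\mathfrak m\to\mathfrak s$ with solvable kernel.
3. With $e=\operatorname{trdeg}_kE$ and $r=\dim_E\mathfrak a/\mathfrak g$,
$$\dim L=2m+e+r+\dim\mathfrak s,\qquad i(L)=e-r+\operatorname{rank}\mathfrak s.$$

*Proof.* Start from $(k,k\oplus L)$ and apply Lemma 1.2 to $k\oplus V$. Then apply Lemma 1.4 repeatedly, setting aside the Weyl factors. Each step lowers $\dim_E\mathfrak a$, so the process ends with a reduced pair.

Each step preserves (1). It also preserves the following property: $\pi$ is a surjective morphism from the action algebroid $E\otimes L$, with solvable kernel. Indeed, a step consists of an extension of scalars and a quotient by an abelian ideal contained in $\mathfrak g/E$. On $\mathfrak m$ the algebroid bracket is the $E$-bilinear extension of the bracket of $L$. This proves (2).

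Take a transcendence basis of $R(\mathfrak a)$ made up of a transcendence basis of $E$, a basis of $\mathfrak s$, and a basis of $\mathfrak a$ modulo $\mathfrak g$. Its matrix of brackets is
$$\begin{pmatrix}0&0&-N^t\\0&B&*\\N&*&*\end{pmatrix}.\tag{$*$}$$
Here $N$ is an $r\times e$ matrix over $E$ of rank $r$, and the corank of $B$ is $\operatorname{rank}\mathfrak s$. The corank of $(*)$ is $i(L)$, which gives (3). ∎

## 2. FROBENIUS LIE ALGEBRAS

**LEMMA 2.1** Let $K\subset E\subset R$ be finitely generated field extensions. A form in $\Omega^2_{E/K}$ which is exact in $\Omega^2_{R/K}$ is exact in $\Omega^2_{E/K}$.

*Proof.* The form is already exact over some finitely generated $E$-subalgebra of $R$. Dividing by a maximal ideal, we find that it is exact over a finite extension of $E$. Now take the trace and divide by the degree. ∎

If the bracket of a Poisson field $R$ is nondegenerate over a central subfield $K$, we denote by $\omega\in\Omega^2_{R/K}$ the closed form defined by $\omega(\{f,\cdot\},\{g,\cdot\})=\{f,g\}$.

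**LEMMA 2.2** Let $(E,\mathfrak a)$ be a pair and $K\subset E$ a subfield such that the action identifies $\mathfrak a/E$ with $\operatorname{Der}_KE$. Then $R=\operatorname{Frac}(k[p,q]\otimes S(\mathfrak a))$ is nondegenerate over $K$. If $\omega$ is exact, then
$$\operatorname{Frac}(A_m\otimes U(\mathfrak a))\cong\mathcal D(E(q)/K),\qquad R\cong\mathcal R(E(q)/K).$$

*Proof.* Let $t_1,\dots,t_r$ be a transcendence basis of $E/K$, and choose $y_i\in\mathfrak a$ acting as $\partial/\partial t_i$. Then $[y_i,y_j]\in E$. Put $\beta=\sum_{i<j}[y_i,y_j]\,dt_i\wedge dt_j$. Inverting the matrix of brackets gives
$$\omega=\sum dp_i\wedge dq_i+\sum dy_i\wedge dt_i-\beta.$$
If $\omega$ is exact, then $\beta=d(\sum u_i\,dt_i)$ with $u_i\in E$, by Lemma 2.1. The elements $y_i-u_i$ then commute. Hence $\mathfrak a\cong E\rtimes\operatorname{Der}_KE$, which gives both isomorphisms. ∎

Suppose $L$ is algebraic, that is, $L=\operatorname{Lie}G$ for a connected linear algebraic group $G$. Put $K=R(L)^L$. By Rosenlicht's theorem [Ro1], $\operatorname{trdeg}_kK=i(L)$ and $R(L)$ is the function field of a homogeneous space $O\subset L^*_K$ of $G_K$. We call $O$ the *generic orbit*. Its $K$-points are the rational sections of the coadjoint quotient.

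**LEMMA 2.3** The form $\omega\in\Omega^2_{R(L)/K}$ is exact in each of the following cases:

1. $L$ is Frobenius and $K=k$.
2. $L$ is algebraic and $K=R(L)^L$.

*Proof.* (1) The bracket of $S(L)$ has degree $-1$, so $\omega$ is homogeneous of degree one. If $\varepsilon$ is the Euler derivation, Cartan's formula gives $\omega=d(\iota_\varepsilon\omega)$.

(2) Choose $f\in O(K')$ with $K'/K$ finite. The pull-back of $\omega$ under $g\mapsto g\cdot f$ is, up to sign, the differential of the left invariant 1-form $f$ on $G$. Apply Lemma 2.1 to $R(L)\subset K'(G)$. ∎

**THEOREM 2.4** Let $L$ be any finite-dimensional Lie algebra over a field $k$ of characteristic zero. Then the following are equivalent:

1. $L$ is Frobenius.
2. $D(L)\cong D_n(k)$ as a $k$-algebra, for some $n$.
3. $R(L)\cong R_n(k)$ as a Poisson $k$-algebra, for some $n$.

*Proof.* We use the notation of Theorem 1.5.

(1) $\Rightarrow$ (2), (3). Since $r\le e$ and $i(L)=0$, we have $r=e$ and $\mathfrak s=0$. So $\mathfrak a/E=\operatorname{Der}_kE$. By Lemmas 2.2 and 2.3, $D(L)\cong\mathcal D(E(q)/k)$ and $R(L)\cong\mathcal R(E(q)/k)$. The field $E(q)$ is purely transcendental over $k$.

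(3) $\Rightarrow$ (1) is clear.

(2) $\Rightarrow$ (1). The center of $D_n(k)$ is $k$, so it contains no Casimir element and $\mathfrak s=0$. Then $E(q)$ is a subfield of $D(L)$ of transcendence degree $e+m=c(L)$. Subfields of $D_n(k)$ have transcendence degree at most $n$ [MR, §6.6]. Comparing Gelfand–Kirillov transcendence degrees gives $\dim L=2n$ [GK1]. Hence $c(L)\le\frac12\dim L$, that is, $i(L)=0$. ∎

**COROLLARY 2.5** Frobenius Lie algebras of the same dimension have isomorphic division rings. If $k$ is algebraically closed, the Gelfand–Kirillov conjecture holds for every algebraic $L$ with $U(L)$ primitive.

*Proof.* The first statement is immediate. For the second, such an $L$ is Frobenius [O1]. ∎

## 3. LIE ALGEBRAS OF NILPOTENT TYPE

Let $(x_i)$ be a basis of $L$, and let $\mathfrak l\subset R(L)\otimes L$ be the kernel of the matrix $([x_i,x_j])$. The Frobenius semiradical $F(L)$ is the sum of the stabilizers of the regular elements of $L^*$. Equivalently, it is the smallest subspace $F$ with $\mathfrak l\subset R(L)\otimes F$. It is an ideal, and it lies in every CP [EO, Remark 1.5].

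**DEFINITION 3.1** $L$ is of *nilpotent type* if every element of $\mathfrak l$ acts nilpotently on $R(L)\otimes(L/\operatorname{rad}L)$.

This is the case whenever $F(L)$ is solvable. In particular it holds if $L$ has a CP, and if $L$ is square integrable, since then $F(L)=Z(L)$.

**THEOREM 3.2** Let $L$ be algebraic of nilpotent type and put $K=R(L)^L$. Then, in Theorem 1.5, $\mathfrak s=0$, $K\subset E$ and
$$D(L)\cong\mathcal D(E(q)/K),\qquad R(L)\cong\mathcal R(E(q)/K).$$
The field $E(q)$ is purely transcendental of degree $c(L)$ over $k$.

*Proof.* Write $R=R(L)$ and identify $\Omega_{R/k}$ with $R\otimes L$. Suppose $\mathfrak s\neq0$, with Casimir element $z\in S(\mathfrak a)$. As $z$ is Poisson central, $dz\in\mathfrak l\subset R\otimes_E\mathfrak m$.

By (1) of Theorem 1.5, $R\otimes\pi$ is the projection $\Omega_{R/k}\to\Omega_{R/E(p,q)}$. So $\pi(dz)$ is twice the generic element of $\mathfrak s$, which is not nilpotent. The solvable ideal $\mathfrak m\cap(E\otimes\operatorname{rad}L)$ of $\mathfrak m$ is killed by $\pi$. Hence $\mathfrak s$ is a subquotient of the $\mathfrak m$-module $E\otimes(L/\operatorname{rad}L)$. Thus $dz$ does not act nilpotently on $R\otimes(L/\operatorname{rad}L)$, a contradiction.

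So $\mathfrak s=0$. By $(*)$, an element of $R$ commuting with $E$ and with all $p_i,q_i$ lies in $E$. Hence $K\subset E$, and $\operatorname{trdeg}_KE=e-i(L)=r$. Therefore $\mathfrak a/E=\operatorname{Der}_KE$, and Lemmas 2.2 and 2.3 apply. ∎

**COROLLARY 3.3** Let $L$ be algebraic and put $K=R(L)^L$.

1. If $F=F(L)$ is commutative, then $K\subset R(F)$ and $D(L)\cong\mathcal D(R(F)(u_1,\dots,u_s)/K)$, where the $u_i$ are indeterminates and $s=c(L)-\dim F$.
2. If $P$ is any CP of $L$, then $D(L)\cong\mathcal D(R(P)/K)$.
3. If $L$ is square integrable, then $D(L)\cong D_n(R(Z(L)))$ and $R(L)\cong R_n(R(Z(L)))$. In particular, $L$ satisfies the Gelfand–Kirillov conjecture.

*Proof.* If $z\in K$, then $dz\in\mathfrak l\subset R(L)\otimes F$, so $z\in R(F)$. Taking $V=F$ in Theorem 1.5 gives (1). The field $R(P)$ is purely transcendental of degree $s$ over $R(F)$, which gives (2). In (3) we have $F=Z(L)$ and $K=R(F)$. ∎

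The next result extends the obstruction of [AOV1], which concerns semi-direct products with a generically free module.

**THEOREM 3.4** Let $k$ be algebraically closed and let $L$ be algebraic of nilpotent type, with adjoint group $G$. Consider the conditions:

1. $D(L)$ is a Weyl field over its center.
2. The generic orbit $O$ has a $K$-point.

Then (1) implies (2). They are equivalent if the stabilizer in $G$ of a generic element of $L^*$ is connected.

*Proof.* The subfield $E$ of $R(L)$ is $L$-stable and algebraically closed in $R(L)$. As $G$ is connected, $E$ is $G$-stable. So $E=K(X)$ for a homogeneous space $X$ of $G_K$, with an equivariant map $O\to X$ [Ro1]. Over $\bar K$ this map is $G/H\to G/M$, and $M^\circ$ is solvable by (2) of Theorem 1.5.

We claim that the unipotent radical $M_u$ acts transitively on $M/H$. The ring $\mathcal O$ is a polynomial ring over $E$ containing $K$ and $L$. So $\operatorname{Spec}\mathcal O$ maps to the closure of $O$ in $L^*_K$. Since $\mathcal O$ is a localization of $S(L)$, the matrix $(*)$ shows that $([x_i,x_j])$ has rank $\dim O$ at every point of $\operatorname{Spec}\mathcal O$. The image therefore avoids the boundary of $O$, which consists of smaller orbits.

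We obtain a dominant morphism from an affine space over $E$ to the generic fiber of $O\to X$. Hence $M/H$ is irreducible and has no nonconstant units. So $M^\circ$ is transitive on $M/H$, and a character of $M^\circ$ which is trivial on $H\cap M^\circ$ is trivial. This gives $M^\circ=M_u(H\cap M^\circ)$ and proves the claim.

(1) $\Rightarrow$ (2). The ring of differential operators of $E(q)/K$ is simple with center $K$. So $K$ is the center of $D(L)$, and $E$ embeds over $K$ in $D_n(K)$. Taking leading monomials for the degree-lexicographic order defines a valuation of $D_n(K)$ with residue field $K$. Its restriction to $E$ is centered at a $K$-point of a smooth compactification of $X$.

By a theorem of Florence [F], a homogeneous space of a linear algebraic group in characteristic zero has a rational point if a smooth compactification has one. So $X(K)\ne\emptyset$. By the claim, the fiber of $O$ over such a point is homogeneous under a unipotent $K$-group. It therefore has a $K$-point.

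(2) $\Rightarrow$ (1), for connected $H$. Now $H$ and $M$ can be defined over $K$, and $M=M_uH$ is connected and solvable. A maximal $K$-torus $T$ of $H$ is maximal in $M$. Since $L$ is of nilpotent type, $T$ lies in the radical of $G$. So $T$ embeds in a torus defined over $k$, and is split.

Thus $M$ is $K$-split and lies in a Borel $K$-subgroup $B$ of $G_K$. By the Bruhat decomposition, $X$ is birational to the product of an affine space and $B/M$. The latter is $K$-rational [Ro2]. So $E(q)/K$ is purely transcendental, and we conclude by Theorem 3.2. ∎

**REMARK 3.5** Exactness of $\omega$ is not automatic. Let $L$ have basis $x_1,x_2,v_1,v_2,z$ and nonzero brackets $[x_i,v_i]=v_i$, $[x_1,x_2]=z$. This Lie algebra is square integrable but not algebraic. Here $\beta=z\,dv_1\wedge dv_2/(v_1v_2)$ has a nonzero double residue. So $\omega$ is not exact and $R(L)\not\cong R_2(k(z))$.

## 4. ARBITRARY ALGEBRAIC LIE ALGEBRAS

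We first recall the semi-simple case. Let $\mathfrak s_0$ be split semi-simple over $k$, with abstract Cartan algebra $\mathfrak t_0$ and Weyl group $W$. Consider the ring of rational differential operators on the base affine space which commute with the torus. It contains $U(\mathfrak s_0)$ and, centrally, $S(\mathfrak t_0)$. By [GK2] these two generate its division ring of fractions, and the center of $U(\mathfrak s_0)$ is $S(\mathfrak t_0)^W$ for the shifted action.

The same statements hold for Poisson fields, with the ordinary action of $W$. Indeed, the Grothendieck resolution is birational to $\mathfrak s_0^*\times_{\mathfrak t_0^*/W}\mathfrak t_0^*$.

**THEOREM 4.1** Let $L$ be any algebraic Lie algebra and let $Z$ be the center of $D(L)$.

1. There are a finite extension $K'/Z$ and a finitely generated extension $E'/K'$ such that $D(L)\otimes_ZK'\cong\mathcal D(E'/K')$.
2. Suppose $k$ is algebraically closed and the generic coadjoint stabilizer in the adjoint group is connected. Then $K'$ can be chosen so that $D(L)\otimes_ZK'\cong D_n(K')$.

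*Proof.* (1) Take $(E,\mathfrak a)$ as in Theorem 1.5. Let $E_1$ be the function field of the $E$-variety of Borel subalgebras of $\mathfrak s$. Let $\mathfrak b\subset E_1\otimes\mathfrak s$ be the generic Borel subalgebra and $\mathfrak n$ its nilradical. Then $\mathfrak b/\mathfrak n=E_1\otimes\mathfrak t$, where $\mathfrak t$ is the abstract Cartan algebra of $\mathfrak s$.

Since $\mathfrak a$ acts on $\mathfrak s$, it acts on $E_1$. We get a pair $(E_1,(E_1\otimes_E\mathfrak a)/\mathfrak n)$, in which the kernel of the action is the commutative ideal $E_1\oplus(E_1\otimes\mathfrak t)$. Lemma 1.2 turns this into a pair $(E_2,\mathfrak a_2)$ such that $\mathfrak a_2/E_2$ acts faithfully on $E_2=E_1(\mathfrak t)$.

Let $\tilde E/E$ be a finite Galois extension, with group $\Gamma$, such that $\tilde E\otimes_E\mathfrak s=\tilde E\otimes_k\mathfrak s_0$ with $\mathfrak s_0$ split. Derivations of $\mathfrak s_0$ are inner. So, if $\mathfrak a_0$ is the centralizer of $\mathfrak s_0$,
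$$\tilde E\otimes\mathfrak a=(\tilde E\otimes\mathfrak s_0)\oplus\mathfrak a_0,\qquad U(\tilde E\otimes\mathfrak a)=U(\mathfrak s_0)\otimes_kU(\mathfrak a_0).\tag{$**$}$$
Over $\tilde E$ our construction is thus the one recalled above, applied to the first factor. In particular $D(\mathfrak a)\subset D(\mathfrak a_2)$.

The group $\Gamma$ acts on $\mathfrak t_0$ by diagram automorphisms. The field $C=k(\mathfrak t_0)^\Gamma$ is central in $D(\mathfrak a_2)$. It is finite over $k(\mathfrak t_0)^{W\rtimes\Gamma}$, which is central in $D(\mathfrak a)$. Hence $D(\mathfrak a)C$ is a division ring.

This division ring contains $\tilde E(\mathfrak t_0)^{W\rtimes\Gamma}$, the field of fractions of the center of $U_E(\mathfrak s)$. An element of $W\rtimes\Gamma$ fixing $C$ pointwise lies in $\Gamma$. By Galois theory, $D(\mathfrak a)C$ therefore contains $\tilde E(\mathfrak t_0)^\Gamma=E(\mathfrak t)$. By the result of [GK2], the inclusion $D(\mathfrak a)C\subset D(\mathfrak a_2)$ becomes an equality after applying $\tilde E\otimes_E-$. So it is an equality. With $K'=ZC$ we obtain
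$$D(L)\otimes_ZK'\cong\operatorname{Frac}(A_m\otimes U(\mathfrak a_2)).$$

The same argument shows that $R_2=\operatorname{Frac}(k[p,q]\otimes S(\mathfrak a_2))$ equals $R(L)\otimes_KK_2$ for a finite extension $K_2$ of $K=R(L)^L$. Its form $\omega$ is exact by Lemma 2.3. As in Theorem 3.2, $K_2\subset E_2$ and $\mathfrak a_2/E_2=\operatorname{Der}_{K_2}E_2$. Lemma 2.2 now gives (1), with $E'=E_2(q)$ and with $K'$ identified with $K_2$.

(2) As in Theorem 3.4, over $\bar K$ the inclusion $E_2\subset R_2$ corresponds to a map $G/H\to G/M$ with irreducible fibers. So $M$ is connected. The kernel of $E_2\otimes L\to\operatorname{Der}E_2$ is an extension of $E_2\otimes\mathfrak b$ by a solvable algebra, so $M$ is solvable. Hence $G/M$ is rational over $\bar K$, and therefore over a finite extension of $K'$. ∎

**REMARK 4.2** A weakened Gelfand–Kirillov conjecture, allowing a finite extension of the center, was proposed in [AOV1]. Part (2) proves it for connected generic stabilizers, except that we do not claim that $K'$ is purely transcendental over $k$.

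## 5. A COUNTEREXAMPLE OF INDEX ONE

**THEOREM 5.1** Let $L=\mathfrak{gl}_3\ltimes S^2(k^3)$ be the stabilizer of a Lagrangian subspace in $\mathfrak{sp}_6$. Then $i(L)=1$, and $D(L)$ is not a Weyl field over any field. For every $j\geq1$, the algebraic Lie algebra $L\times k^{j-1}$ has index $j$ and its division ring is not a Weyl field.

We have $D(L\times k^{j-1})=D(L\otimes k')$, where $k'$ is a rational function field over $k$. Being a Weyl field is preserved when the ground field is replaced by its algebraic closure. So it suffices to treat $L$, with $k$ algebraically closed.

Apply Lemma 1.2 to $k\oplus S^2(k^3)$. Then $E=k(v_{ij})$, where $v=(v_{ij})$ is the generic symmetric $3\times3$ matrix. The pair is reduced, with $\mathfrak a/\mathfrak g=\operatorname{Der}_kE$ and $\mathfrak s=\mathfrak{so}(v)$. Hence $i(L)=1$.

Let $d_1,d_2,d_3$ be the leading principal minors of $v$, and put
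$$a_1=d_2,\qquad a_2=d_1d_3,\qquad a_3=a_1a_2.$$
Then $E=k(a_1,a_2,d_1,v_{12},v_{13},v_{23})$. The even Clifford algebra of $v$ is the quaternion algebra $(a_1,a_2)$, and $\mathfrak s$ is its Lie algebra of pure quaternions.

Put $\tilde E=E(\alpha_1,\alpha_2)$ with $\alpha_i^2=a_i$, and $\alpha_3=\alpha_1\alpha_2$. Then $\mathfrak s$ has a basis $x_i=\alpha_ih_i$, where
$$h_1=h,\qquad h_2=e+f,\qquad h_3=\sqrt{-1}\,(e-f)$$
and $e,h,f$ is the standard basis of a copy $\mathfrak s_0$ of $\mathfrak{sl}_2(k)$. The Galois group acts on the $h_i$ by signs. The element
$$t=h_1^2+h_2^2+h_3^2+1=(h+1)^2+4fe$$
lies in $D(L)$.

In $(**)$, the ring $U(\mathfrak a_0)$ consists of twisted differential operators on $\tilde E$, so it is simple with center $k$. Thus $D(\mathfrak s_0)\otimes U(\mathfrak a_0)$ is simple with center $k(t)$. A central element of $D(L)$ also commutes with $\tilde E$, which is separable algebraic over $E$. It follows that the center of $D(L)$ is $k(t)$. Moreover $(**)$ is Galois stable. So every $y\in L$ can be written as
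$$y=y_0+\sum_jc_j(y)x_j,\qquad c_j(y)\in E,\quad[y_0,\mathfrak s_0]=0.\tag{$\bullet$}$$

The obstruction is contained in the following lemma.

**LEMMA 5.2** Let $Z$ be a Poisson field of odd characteristic $\ell$ containing $\sqrt{-1}$. Let $\nu$ be a discrete valuation of $Z$ whose valuation ring is closed under the bracket. Let $U_1,U_2,U_3\in Z^\times$ satisfy
$$\nu(U_1+U_2+U_3)=0,\qquad\{U_i,U_j\}^2=-64\,U_1U_2U_3\quad(i\ne j).$$
Suppose the quaternion algebra $(U_1,U_2)$ is ramified at $\nu$. Then $\ell$ divides $\nu(A)$ for every $A\in Z^\times$ which Poisson commutes with $U_1,U_2,U_3$.

*Proof.* Both $-1$ and $U_1U_2U_3$ are squares. So the three algebras $(U_i,U_j)$, $i<j$, are isomorphic. Since they are ramified, exactly two of the $\nu(U_i)$ are odd, say $\nu(U_1)$ and $\nu(U_2)$.

If $\nu(U_1+U_2)>\min(\nu(U_1),\nu(U_2))$, then $U_1/U_2$ is a unit with residue $-1$, and $(U_1,U_2)$ is unramified. So $\nu(U_1+U_2)$ equals this minimum and is odd. As $\nu(U_3)$ is even and $\nu(U_1+U_2+U_3)=0$, we get $\nu(U_3)=0$ and $\nu(U_1),\nu(U_2)>0$. Consequently
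$$\nu\Big(\frac{\{U_1,U_2\}}{U_1U_2}\Big)=-\tfrac12\big(\nu(U_1)+\nu(U_2)\big)<0.$$

Let $\varpi$ be a uniformizer. For $g\in Z^\times$ the element $\{\varpi,g\}/g$ lies in the valuation ring. Let $\gamma(g)$ be the vector $(\nu(g),\{\varpi,g\}/g)$, taken over the residue field. Writing $g$ and $g'$ as powers of $\varpi$ times units, we find that $\varpi\{g,g'\}/(gg')$ lies in the valuation ring and has residue $\det(\gamma(g),\gamma(g'))$.

Hence $\gamma(U_1)$ and $\gamma(U_2)$ are independent, while $\det(\gamma(A),\gamma(U_i))=0$ for $i=1,2$. So $\gamma(A)=0$. ∎

*Proof of the theorem.* Suppose $D(L)$ is a Weyl field. Since $\dim L=15$, we may write $D(L)=\operatorname{Frac}A_7[t]$, with Weyl generators $p_i,q_i$.

**(a) Reduction modulo a prime.** Write the standard basis vectors of $L$ and the $a_i$ as fractions $b^{-1}c$ of nonzero elements of $A_7[t]$. Let $d$ bound the degrees of all these $b,c$ in $p,q$. Next write these $b,c$, as well as $p_i,q_i,t,a_i,x_i$ and the nonzero $c_j(y)$ for basis vectors $y$, as fractions of elements of $U(L)$.

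Only finitely many nonzero coefficients occur. Together with $\sqrt{-1}$ they generate a field $k_0$. By Cassels' theorem [C], for infinitely many primes $\ell$ there is an embedding $k_0\subset\mathbb Q_\ell$ making all these coefficients units. Fix such an $\ell>\max(d,2)$. Let $\Lambda$ be the ring of integers of the maximal unramified extension $k_1$ of $\mathbb Q_\ell$, with residue field $\kappa=\overline{\mathbb F}_\ell$.

The $\ell$-adic valuation of $U(L_\Lambda)$ extends to $D(L_{k_1})$. Its valuation ring $\mathcal V$ satisfies $\mathcal V/\ell\mathcal V=D(L_\kappa)$, and all the elements listed above are units of $\mathcal V$. We get a homomorphism $A_7(\kappa)[t]\to D(L_\kappa)$ whose image generates $D(L_\kappa)$ as a division ring.

The source is a domain, finite over its center $\kappa[t,p_i^\ell,q_i^\ell]$. The center $Z$ of the target has transcendence degree $15$. So the homomorphism is injective on the center, and hence injective. With $K=\kappa(t)$ and $C=K[p_i^\ell,q_i^\ell]$ we obtain
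$$D(L_\kappa)=D_7(K),\qquad Z=\operatorname{Frac}C.$$

For $u,w\in Z$ with lifts $\tilde u,\tilde w\in\mathcal V$, let $\{u,w\}$ be the residue of $[\tilde u,\tilde w]/\ell$. This does not depend on the lifts and is a Poisson bracket on $Z$. Taking lifts in $A_7(\Lambda)[t]$ shows that $K$ is Poisson central and that $\{C,C\}\subset C$.

**(b) Three central elements.** Put $\eta_i=h_i^\ell-h_i\in U(\mathfrak{sl}_2(\Lambda))$. Modulo $\ell$ these elements are central, $\eta_2\equiv e^\ell+f^\ell$, and $\eta_3\equiv\pm\sqrt{-1}(e^\ell-f^\ell)$. The relation of Rudakov and Shafarevich [RS] reads
$$\eta_1^2+\eta_2^2+\eta_3^2\equiv t\,(t^{(\ell-1)/2}-1)^2\pmod\ell.$$

From $he^\ell=e^\ell(h+2\ell)$ we get $[\eta_1,e^\ell]\equiv-2\ell e^\ell$ modulo $\ell^2$. Similarly $[\eta_1,f^\ell]\equiv2\ell f^\ell$. So $\{\eta_1,\eta_2\}^2=-4\eta_3^2$. The same holds after cyclic permutation, because $h_1\mapsto h_2\mapsto h_3\mapsto h_1$ is an automorphism.

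The Galois invariants of $\Lambda[\alpha_1^{\pm1},\alpha_2^{\pm1}]\otimes U(\mathfrak{sl}_2(\Lambda))$ are generated by the $a_i^{\pm1}$ and the $x_i$. So they lie in $\mathcal V$, and congruences between them remain valid there. Let $U_i$ and $A_i$ be the residues in $D(L_\kappa)$ of $\eta_i^2$ and $a_i^\ell$. The $A_i$ are central. By $(\bullet)$ we have $[y,\eta_i^2]=\sum_jc_j(y)[x_j,\eta_i^2]\in\ell\mathcal V$, so the $U_i$ are central too. The relations above give
$$U_1+U_2+U_3\in K^\times,\qquad\{U_i,U_j\}^2=-64\,U_1U_2U_3\quad(i\neq j).$$
Also $\{A_i,U_j\}=0$, since $a_i$ commutes with $\eta_j^2$.

Finally, $A_iU_i=\xi_i^2$, where $\xi_i$ is the residue of $x_i^\ell-a_i^{(\ell-1)/2}x_i$. This residue is nonzero, as it has degree $\ell$ in $\mathfrak{gl}_3$. Since $[D(L_\kappa):Z]$ is odd, $\xi_i\in Z$. So $U_i\ne0$, and $U_i\equiv A_i$ modulo squares in $Z$.

**(c) A ramified valuation.** Let $Z_0\subset Z$ be generated over $\kappa$ by the elements $y^\ell-y^{[\ell]}$, $y\in L_\kappa$. It is a rational function field, and $A_1,A_2$ belong to a system of independent generators. So the quaternion algebra $(A_1,A_2)$ is not split over $Z_0$. The degree $[Z:Z_0]$ divides $\ell^{15}$ and is odd. Hence $(U_1,U_2)\cong(A_1,A_2)$ is not split over $Z$.

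A Brauer class of order two over $Z$ which is unramified at every prime element of $C$ comes from $\operatorname{Br}K$, by purity and homotopy invariance [CS]. But $\operatorname{Br}K=0$ by Tsen's theorem. So $(A_1,A_2)$ is ramified at the valuation $\nu$ of some prime element of $C$. In particular $\nu(A_i)\ne0$ for some $i$. By Lemma 5.2,
$$|\nu(A_i)|\ge\ell.$$

**(d) A degree bound.** The algebra $A_7(K)$ is free over $C$ of rank $\rho=\ell^{14}$. The monomials with all exponents less than $\ell$ form a basis. Let $\mathrm N$ be the determinant of left multiplication.

Let $b\ne0$ have degree at most $d$ in $p,q$. Then so do the entries of its matrix, up to the difference of the degrees of the two basis monomials. These differences cancel in the determinant. So $\mathrm N(b)$ is nonzero of degree at most $d\rho$ in $p,q$, that is, at most $d\rho/\ell$ in the variables of $C$. Therefore $0\le\nu(\mathrm N(b))\le d\rho/\ell$.

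From $a_i=b^{-1}c$ we get $A_i^\rho=\mathrm N(A_i)=(\mathrm N(c)/\mathrm N(b))^\ell$. Hence $|\nu(A_i)|\le d<\ell$, contradicting (c). ∎

**REMARK 5.3** In $R(L)$ the Casimir element is $z=x_1^2/a_1+x_2^2/a_2+x_3^2/(a_1a_2)$. This equation can be solved rationally for $a_1$. Hence $R(L)^L=k(z)$, and $R(L)$ is purely transcendental over $R(L)^L$. So rationality of the generic orbit does not imply the Gelfand–Kirillov conjecture, even in index one.
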